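\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\Proof}{\noindent\textit{Proof.}\hspace{2mm}}
\newcommand{\Remark}{\noindent\textit{Remark.}\hspace{2mm}}
\newcommand{\qeda}{\hfill$\square$\medskip}
\title{\bf On the accessory parameters of the punctured sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\small\noindent{\bf Abstract} Given $n$ points of the Riemann sphere, we locate in an explicit polytope the accessory parameters of the hyperbolic metric with cusps or conical singularities at these points. They are expressed by means of a symmetric nonnegative matrix with prescribed row sums. For cusps, twice this matrix satisfies the subtour inequalities of the travelling salesman problem, and each of these inequalities is sharp. We also prove that the classical Liouville action is a nondecreasing function of the mutual distances of the points.}\smallskip

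\noindent{\it\footnotesize 2020 Mathematics Subject Classification}. {\scriptsize 30F10, 30F45, 34M03, 35J61, 52C25}.\\
{\it\footnotesize Key words}. {\scriptsize Liouville equation, accessory parameters, dimensional reduction, contractions, spanning trees}

\section{Introduction}

Let $z_1,\dots,z_n$ be distinct points of $\C$ and let $\alpha_1,\dots,\alpha_n\in(0,1]$ satisfy $A:=\sum\alpha_i>2$. It is classical (see \cite{Hei}) that the equation
\begin{equation}\label{liou}
-\Delta\vf+2e^{\vf}=0\qquad\text{in }\C\setminus\{z_1,\dots,z_n\}
\end{equation}
has exactly one solution such that $\vf=-4\ln|z|+O(1)$ at infinity and, near $z_i$,
$$
\vf=\begin{cases}-2\alpha_i\ln|z-z_i|+O(1)&\text{if }\alpha_i<1,\\
-2\ln|z-z_i|-2\ln\big|\ln|z-z_i|\big|+O(1)&\text{if }\alpha_i=1.\end{cases}
$$
The metric $e^\vf|dz|^2$ has curvature $-1$ and area $2\pi(A-2)$. The function $T=\vf_{zz}-\frac12\vf_z^2$ is rational, it is $O(|z|^{-4})$ at infinity, and
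\begin{equation}\label{T}
T(z)=\sum_{i=1}^n\left(\frac{h_i}{2(z-z_i)^2}+\frac{c_i}{z-z_i}\right),\qquad h_i=\alpha_i(2-\alpha_i),
\end{equation}
see e.g. \cite{TZ}. The numbers $c_i$ are the {\bf accessory parameters}. When all the $\alpha_i$ are equal to $1$, a quotient of two solutions of $y''+\frac12Ty=0$ inverts the universal covering map of the punctured sphere. The {\bf accessory parameter problem}, which goes back to Klein and Poincar\'e, is {\it to find the $c_i$ from the $z_i$}. The decay of $T$ gives three linear relations, which settle the case $n=3$. For $n\geq4$ the main results are of the following kinds.\smallskip

\noindent(i) The $c_i$ have been computed for special configurations, such as those with many symmetries. We refer to Hempel \cite{Hem} for an account of the classical theory.\smallskip

\noindent(ii) They are real analytic functions of the points, and their behaviour when points coalesce is known (Kra \cite{Kra}, Zograf and Takhtajan \cite{ZT}).\smallskip

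\noindent(iii) They derive from a real potential $S$, the {\bf classical Liouville action}:
\begin{equation}\label{pol}
dS=-4\pi\,{\rm Re}\sum_i c_i\,dz_i .
\end{equation}
This was conjectured by Polyakov and proved in \cite{ZT}, \cite{CMS}, \cite{TZ}. Expansions based on \eqref{pol} and on classical conformal blocks are studied in \cite{HJ}, \cite{FP}.\smallskip

In this article we ask where the vector $(c_1,\dots,c_n)$ can lie when the number and the position of the points are arbitrary. We do not obtain a closed formula, and in that strong sense the problem is not solved here. We obtain an explicit polytope which contains this vector. To our knowledge the following statements are new.\medskip

\noindent{\bf Theorem A}. {\it There exist numbers $w_{ij}=w_{ji}$, $i\neq j$, with
\begin{equation}\label{w}
0\leq w_{ij}\leq\alpha_i\alpha_j,\qquad\sum_{j\neq i}w_{ij}=h_i,
\end{equation}
such that
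\begin{equation}\label{rep}
c_i=\sum_{j\neq i}\frac{w_{ij}}{z_j-z_i},\qquad T(z)=\frac12\sum_{i<j}w_{ij}\frac{(z_i-z_j)^2}{(z-z_i)^2(z-z_j)^2}.
\end{equation}}

Information on one parameter at a time is the kind of result that the reflection method of J\o rgensen \cite{Jo} provides. The substance of Theorem A is the symmetry of $w$, which ties the parameters together. The second formula in \eqref{rep}, multiplied by $dz^2$, is invariant under M\"obius maps. Hence one may take $z_n=\infty$, with the convention $1/(z_n-z_i)=0$.

For the uniformization of the punctured sphere $w$ is doubly stochastic, and more is true.\medskip

\noindent{\bf Theorem B}. {\it Assume $\alpha_1=\dots=\alpha_n=1$. Then $w$ can be chosen so that
\begin{equation}\label{sub}
\sum_{i,j\in E,\ i<j}w_{ij}\leq\frac{|E|-1}{2}\qquad\text{for every }E\subset\{1,\dots,n\},\ 2\leq|E|\leq n-1.
\end{equation}
For no $n$ and no $E$ can the right-hand side be replaced by a smaller constant. If $z_n=\infty$, there is a probability $p$ on the set of spanning trees $\tau$ of $\{1,\dots,n-1\}$ such that
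\begin{equation}\label{tree}
c_i=\frac12\sum_\tau p(\tau)\sum_{j:\,\{i,j\}\in\tau}\frac1{z_j-z_i},\qquad 1\leq i\leq n-1.
\end{equation}}

Thus $2w$ belongs to the subtour polytope of Dantzig, Fulkerson and Johnson \cite{DFJ}. In particular $w_{ij}\leq\frac12$, and therefore
$$|c_i|\leq\frac12\Big(\frac1{d_i'}+\frac1{d_i''}\Big),$$
where $d_i'$ and $d_i''$ are the distances from $z_i$ to its two nearest neighbours. For the punctures $0,1,x,\infty$, the parameter at $x$ lies in the triangle with vertices $-\frac1{2x}$, $\frac1{2(1-x)}$ and $\frac1{2(1-x)}-\frac1{2x}$.

Our last result concerns the action. We take \eqref{pol} as the definition of $S$, up to an additive constant, on the space of $n$-tuples $Z=(z_1,\dots,z_n)$ of distinct points of $\C$. The existence of such a primitive is proved again in Section 4.\medskip

\noindent{\bf Theorem C}. {\it If $|z_i'-z_j'|\leq|z_i-z_j|$ for all $i,j$, then
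\begin{equation}\label{mono}
0\leq S(Z)-S(Z')\leq4\pi\sum_{i<j}\alpha_i\alpha_j\ln\frac{|z_i-z_j|}{|z_i'-z_j'|}.
\end{equation}
For arbitrary $Z$ and $Z'$,
\begin{equation}\label{lip}
S(Z')-S(Z)\leq2\pi\Big(\sum_ih_i\Big)\ln\max_{i\neq j}\frac{|z_i'-z_j'|}{|z_i-z_j|},
\end{equation}
with equality if $Z'$ is a dilate of $Z$.}\medskip

In \eqref{mono} it is not assumed that $Z$ can be moved to $Z'$ in the plane with decreasing distances. The statement is thus an analogue, for equation \eqref{liou}, of the Kneser--Poulsen theorem for the area of a union of discs, due to Bezdek and Connelly \cite{BC}.

The proofs take place in $\R^4$, where we minimize a renormalized $L^2$-norm of $-\Delta\Phi+2e^\Phi-m$, with $m$ a smoothing of the singularities. The principle that the square of an equation in dimension $d+2$ reproduces its action in dimension $d$ is the dimensional reduction of Parisi and Sourlas \cite{PS}; see \cite{KLP}, \cite{ADG} for rigorous probabilistic versions. The use of a motion in $\R^4$ comes from \cite{BC}, and our first variation formula plays the part taken there by the formula of Csik\'os \cite{Cs}. We use no theorem from these papers.

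\section{A problem in dimension four}

\subsection{The functional}

Fix $\e\in(0,1]$ and $P=(P_1,\dots,P_n)\in(\R^4)^n$. For $X\in\R^4$ put
$$q_i=|X-P_i|^2+\e^2,\qquad m_i=\frac{4\alpha_i\e^2}{q_i^2},\qquad\mu_i=\frac{8\alpha_i\e^2}{q_i^3},$$
and $m=\sum m_i$, $\mu=\sum\mu_i$. Direct computation gives
\begin{equation}\label{ker}
\nabla m_i=-2\mu_i\,(X-P_i),\quad q_i\mu_i=2m_i,\quad-\Delta\frac{\alpha_i}{q_i}=\mu_i,\quad\int_{\R^4}\mu_i\,dX=4\pi^2\alpha_i .
\end{equation}
Let $\omega=1+|X|^2$. Let $\Sigma=\R^4\cup\{\infty\}$ be the round sphere with metric $g=\omega^{-2}|dX|^2$ and volume element $d\sigma=\omega^{-4}dX$. Each $q_i/\omega$ is smooth and positive on $\Sigma$. If $v\in C^\infty(\Sigma)$, then $D^kv=O(|X|^{-k-1})$ at infinity for $k\geq1$. To such a $v$ we associate
\begin{equation}\label{U}
\Phi=v-2\ln\omega,\qquad U=\tfrac14\big(-\Delta\Phi+2e^\Phi-m\big).
\end{equation}
Set $U_0=2/\omega$, $\mu_0=-\Delta U_0=16\omega^{-3}$ and $b=8\omega^{-2}-m$. Since $\Delta\ln\omega=4\omega^{-1}+4\omega^{-2}$,
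\begin{equation}\label{U0}
4(U-U_0)=-\Delta v+2e^\Phi+b=O(|X|^{-3}).
\end{equation}
The following is a renormalization of the divergent integral $\int(2U^2-\mu\Phi)\,dX$:
\begin{equation}\label{J}
J(P,v)=\int_{\R^4}\Big(2(U-U_0)^2+U_0(2e^\Phi-m)+\mu_0v-\mu\Phi\Big)dX .
\end{equation}

\begin{proposition}\label{exist}
The infimum $I_\e(P)$ of $J(P,\cdot)$ on $C^\infty(\Sigma)$ is attained. The function $I_\e$ is locally Lipschitz continuous and invariant under $O(4)$.
\end{proposition}

\Proof We expand the square by means of \eqref{U0} and integrate by parts, using
$$\Delta\omega^{-2}=8\omega^{-3}-24\omega^{-4},\qquad\Delta q_i^{-2}=8q_i^{-3}-24\e^2q_i^{-4}.$$
No boundary term appears at infinity, and we find
$$-\frac12\int_{\R^4}e^\Phi\Delta v\,dX+2\int_{\R^4}U_0e^\Phi dX=\int_\Sigma\Big(\frac12|\nabla v|_g^2+12\Big)e^vd\sigma,$$
$$-\tfrac14\Delta b+\mu_0-\mu=48\omega^{-4}-24\sum_i\alpha_i\e^4q_i^{-4}.$$
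By conformal invariance of the Paneitz operator $\mathcal P=\Delta_g^2-8\Delta_g$, we also have $\int_{\R^4}(\Delta v)^2dX=\int_\Sigma v\,\mathcal Pv\,d\sigma$. Therefore
\begin{equation}\label{J2}
\begin{aligned}
J(P,v)={}&\int_\Sigma\Big(\frac18(\Delta_gv)^2+|\nabla v|^2_g+\frac12e^v|\nabla v|_g^2\Big)d\sigma\\
&+\int_\Sigma\Big(\frac12e^{2v}+ae^v-\beta v\Big)d\sigma+C(P),
\end{aligned}
\end{equation}
where
$$a=16-\tfrac12\omega^2m,\qquad\beta=24\sum_i\alpha_i\e^4(\omega/q_i)^4-48,$$
and $C(P)=\int_{\R^4}(\frac18b^2-U_0m+2\mu\ln\omega)\,dX$. The functions $a$ and $\beta$ are smooth on $\Sigma$, and $a$, $\beta$, $C$ depend smoothly on $P$. Since $\sigma(\Sigma)=\int\e^4q_i^{-4}dX=\pi^2/6$,
$$\int_\Sigma\beta\,d\sigma=4\pi^2(A-2)>0.$$

Functionals of the type \eqref{J2} are familiar in conformal geometry \cite{CY}. By the embedding $H^2(\Sigma)\subset W^{1,4}(\Sigma)$ and Trudinger's inequality \cite{Tr}, $e^v$ stays bounded in every $L^p$, $p<\infty$, when $v$ stays bounded in $H^2(\Sigma)$. Thus \eqref{J2} defines $J$ on $H^2(\Sigma)$. Along a weakly convergent sequence, $e^v$ converges in all these $L^p$ and $\nabla v$ converges in $L^3$. Hence $J$ is weakly lower semicontinuous. Denoting by $\bar v$ the mean of $v$, we get from Jensen's inequality
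$$J(P,v)\geq\kappa\|v-\bar v\|_{H^2}^2+\kappa e^{2\bar v}-4\pi^2(A-2)\bar v-K,$$
with $\kappa>0$ and $K$ locally uniform in $P$. So minimizers exist in $H^2(\Sigma)$, and they are bounded there locally uniformly in $P$. This implies that the minimum is locally Lipschitz in $P$.

A minimizer satisfies
$$\tfrac14\mathcal Pv=e^v\big(\Delta_gv+\tfrac12|\nabla v|_g^2-e^v-a\big)+\beta .$$
The right-hand side belongs to $L^p$ for all $p<2$. Then $v\in W^{4,p}$ for $1<p<2$, and thus $v\in W^{2,r}$ for all $r<\infty$. The usual bootstrap gives $v\in C^\infty(\Sigma)$. The invariance is clear from \eqref{J}.\qeda

\subsection{Two identities and the first variation}

From now on $v$ is a minimizer, $\Phi$ and $U$ are given by \eqref{U}, and $L=-\Delta+2e^\Phi$. By the maximum principle, a function $f$ which tends to $0$ at infinity and satisfies $Lf\geq0$ is nonnegative. By \eqref{ker}, $0$ and $\alpha_i/q_i$ are a subsolution and a supersolution of
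$$L\psi_i=\mu_i\qquad\text{in }\R^4 .$$
This equation has therefore a unique solution tending to $0$ at infinity, and
\begin{equation}\label{psi}
0\leq\psi_i\leq\alpha_i/q_i .
\end{equation}
Interior estimates give $\nabla\psi_i=O(|X|^{-3})$.

\begin{proposition}\label{ident}
We have $U=\sum_i\psi_i$ and
\begin{equation}\label{id1}
\nabla\Phi=-2\sum_i\psi_i\,(X-P_i),
\end{equation}
\begin{equation}\label{id2}
\sum_iq_i\psi_i=2 .
\end{equation}
\end{proposition}

\Proof Compactly supported variations of $v$ in \eqref{J} give
$$L(U-U_0)+2e^\Phi U_0+\mu_0-\mu=0,$$
that is $LU=\mu$. Since $U$ tends to $0$ at infinity, $U=\sum\psi_i$.

Differentiating \eqref{U} we obtain $L\nabla\Phi=4\nabla U+\nabla m$. On the other hand, by \eqref{ker},
$$L\big(2\psi_i(X-P_i)\big)=2\mu_i(X-P_i)-4\nabla\psi_i=-\nabla m_i-4\nabla\psi_i .$$
Each component of $\nabla\Phi+2\sum\psi_i(X-P_i)$ is therefore annihilated by $L$. It tends to $0$ at infinity, and \eqref{id1} follows.

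The divergence of \eqref{id1} reads $2\sum(X-P_i)\cdot\nabla\psi_i=-\Delta\Phi-8U$. For $\Xi=\sum q_i\psi_i$ we deduce
$$L\Xi=\sum_i\big(q_i\mu_i-8\psi_i-4(X-P_i)\cdot\nabla\psi_i\big)=2m+8U+2\Delta\Phi=4e^\Phi ,$$
that is $L(\Xi-2)=0$. By \eqref{U0}, $|X|^2U\to2$ at infinity, and so $\Xi\to2$. Hence $\Xi=2$.\qeda

We define
$$\gamma_{ij}=\int_{\R^4}\mu_i\psi_j\,dX=\int_{\R^4}\big(\nabla\psi_i\cdot\nabla\psi_j+2e^\Phi\psi_i\psi_j\big)dX .$$
The fundamental solution of $-\Delta$ in $\R^4$ is $(4\pi^2|X|^2)^{-1}$, so that $\int\mu_i|X-P_j|^{-2}dX=4\pi^2\alpha_i/q_i(P_j)$. Together with \eqref{psi} this yields
\begin{equation}\label{gam}
\gamma_{ij}=\gamma_{ji}\geq0,\qquad\gamma_{ij}|P_i-P_j|^2\leq4\pi^2\alpha_i\alpha_j .
\end{equation}

\begin{proposition}\label{var}
The following properties hold:\smallskip

\noindent{\rm(i)} For each $i$,
\begin{equation}\label{force}
\nabla_{P_i}J(P,v)=\int_{\R^4}\big(U\nabla m_i-\mu_i\nabla\Phi\big)dX=2\sum_j\gamma_{ij}(P_i-P_j).
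\end{equation}

\noindent{\rm(ii)} If $t\mapsto P(t)$ is smooth, then for almost all $t$, and for any minimizer at $P(t)$,
\begin{equation}\label{dI}
\frac d{dt}I_\e(P(t))=\sum_{i<j}\gamma_{ij}\frac d{dt}|P_i-P_j|^2 .
\end{equation}
\end{proposition}

\Proof (i) For fixed $v$ we have $\nabla_{P_i}m=-\nabla m_i$, $\nabla_{P_i}\mu=-\nabla\mu_i$ and $\nabla_{P_i}U=\frac14\nabla m_i$. Differentiating \eqref{J} and integrating $\Phi\nabla\mu_i$ by parts gives the first equality. By \eqref{ker} and Proposition \ref{ident}, the integrand equals
$$2\mu_i\sum_j\psi_j\big((X-P_j)-(X-P_i)\big)=2\sum_j\mu_i\psi_j(P_i-P_j).$$

\noindent(ii) The function $I_\e(P(\cdot))$ is differentiable almost everywhere. Let $t$ be a point of differentiability and $v$ a minimizer at $P(t)$. The function $s\mapsto J(P(s),v)-I_\e(P(s))$ is nonnegative and vanishes at $t$. Its derivative at $t$ is therefore zero, and we conclude by (i).\qeda

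\section{Planar configurations}

In this section we write $X=(z,y)\in\C\times\R^2$ and take $P_i=(z_i,0)$. We denote by $\nabla'$ the gradient in the two real variables of $z$, and by $dx$ the Lebesgue measure on $\C$.

\subsection{Reduction to the Liouville equation}

Put
$$\vf_\e=\Phi(\cdot,0),\qquad c_i^\e=\frac1{4\pi}\int_\C m_i\,\partial_z\vf_\e\,dx,\qquad w_{ij}^\e=\frac{\gamma_{ij}|z_i-z_j|^2}{4\pi^2}.$$
By \eqref{gam}, $w^\e$ is symmetric and $0\leq w_{ij}^\e\leq\alpha_i\alpha_j$.

\begin{lemma}\label{red}
The function $\vf_\e$ satisfies
\begin{equation}\label{lioue}
-\Delta\vf_\e+2e^{\vf_\e}=m=\sum_i\alpha_i\Delta\ln q_i\qquad\text{in }\C,
\end{equation}
where $\Delta$ is the Laplacian of the plane. Moreover $|\partial_z\vf_\e|\leq1/\e$ and
\begin{equation}\label{ce}
c_i^\e=\sum_{j\neq i}\frac{w_{ij}^\e}{z_j-z_i}.
\end{equation}
\end{lemma}

\Proof The last two components of \eqref{id1} are
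\begin{equation}\label{rad}
\nabla_y\Phi=-2Uy .
\end{equation}
Hence $\Delta_y\Phi=-4U$ on $\{y=0\}$, and there \eqref{U} reduces to \eqref{lioue}. The first two components give $\partial_z\vf_\e=-\sum\psi_j\overline{(z-z_j)}$. Since $|z-z_j|\leq q_j/2\e$, the bound follows from \eqref{id2}.

Let $r=|y|$. By \eqref{ker} and \eqref{rad},
$$\partial_r(m_i\nabla'\Phi)=-2r\big(\mu_i\nabla'\Phi+m_i\nabla'U\big).$$
We integrate by parts in $z$ and then use polar coordinates in $y$:
$$\int_{\R^4}(U\nabla'm_i-\mu_i\nabla'\Phi)\,dX=-\int_{\R^4}(m_i\nabla'U+\mu_i\nabla'\Phi)\,dX=-\pi\int_\C m_i\nabla'\vf_\e\,dx .$$
By \eqref{force} this vector is $2\sum_j\gamma_{ij}(z_i-z_j)$. As a complex number, $\nabla'\vf_\e$ is the conjugate of $2\partial_z\vf_\e$. Thus $4\pi^2c_i^\e=-\sum_j\gamma_{ij}\overline{(z_i-z_j)}$, which is \eqref{ce}.\qeda

The next lemma says that the weights do not increase when points are added.

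\begin{lemma}\label{comp}
Let $F\subset\{1,\dots,n\}$ satisfy $\sum_{i\in F}\alpha_i>2$, and mark with a tilde the objects attached to the family $(z_i,\alpha_i)_{i\in F}$ and to the same $\e$. Then $w^\e_{ij}\leq\tilde w^\e_{ij}$ for $i,j\in F$.
\end{lemma}

\Proof The function $f=\tilde\Phi-\Phi=\tilde v-v$ is continuous on $\Sigma$, and $\tilde m\leq m$. On the plane $\{y=0\}$, equation \eqref{lioue} shows that $\Delta f>0$ wherever $f>0$. Thus $f_+$ is bounded and subharmonic in $\C$, hence constant, and the constant is $0$ by the strict inequality. So $f\leq0$ on this plane and at $\infty$.

Suppose that $f$ has a positive maximum on $\Sigma$. It is attained at a point of $\R^4$ where $y\neq0$. There $\nabla f=0$, hence $\tilde U=U$ by \eqref{rad}. Then \eqref{U} gives, at this point,
$$\Delta f=2(e^{\tilde\Phi}-e^\Phi)+m-\tilde m>0,$$
a contradiction. Therefore $\tilde\Phi\leq\Phi$. It follows that $L\tilde\psi_j\geq\mu_j$ for $j\in F$, so that $\psi_j\leq\tilde\psi_j$ and $\gamma_{ij}\leq\tilde\gamma_{ij}$.\qeda

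\subsection{Passage to the limit}

\begin{lemma}\label{conv}
As $\e\to0$, $\vf_\e\to\vf$ in $C^\infty_{loc}(\C\setminus\{z_1,\dots,z_n\})$ and $c_i^\e\to c_i$.
\end{lemma}

\Proof {\it Step 1.} Put $\vf_0=\vf$ and, for $0\leq\e\leq1$,
$$k_\e=\prod_i(|z-z_i|^2+\e^2)^{-\alpha_i},\qquad\chi_\e=\vf_\e-\ln k_\e .$$
Outside the points $z_i$ we have $\Delta\chi_\e=2k_\e e^{\chi_\e}$. Let $0\leq\e<\e'$ and $f=\chi_\e-\chi_{\e'}$. The function $f$ is bounded from above, and $\Delta f>0$ wherever $f>0$, because $k_\e>k_{\e'}$. Isolated points are removable for bounded subharmonic functions, so $f_+=0$ as in the preceding proof. Thus $\chi_\e$ decreases as $\e\downarrow0$ and stays above $\chi_0$. By elliptic estimates $\vf_\e$ converges in $C^\infty_{loc}$, outside the points $z_i$, to some $\vf_*\geq\vf$.

Integrating \eqref{lioue} we get $2\int e^{\vf_\e}dx=4\pi A-8\pi$. By Fatou's lemma,
$$\int_\C e^{\vf_*}dx\leq2\pi(A-2)=\int_\C e^\vf dx,$$
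and therefore $\vf_*=\vf$.\smallskip

\noindent{\it Step 2.} Let $T_\e=\partial_z^2\vf_\e-\frac12(\partial_z\vf_\e)^2$. By \eqref{lioue}, $4\partial_{\bar z}T_\e=m\,\partial_z\vf_\e-\partial_zm$. If $D$ is a fixed closed disc with centre $z_i$ which contains no other $z_j$, Stokes' formula gives
$$\frac1{2\pi\sqrt{-1}}\oint_{\partial D}T_\e\,dz=\frac1{4\pi}\int_D\big(m\,\partial_z\vf_\e-\partial_zm\big)dx .$$
By Step 1 the left-hand side tends to $c_i$. The integrals $\int_D\partial_zm\,dx$, $\int_{\C\setminus D}m_i\,dx$ and $\int_Dm_j\,dx$, $j\neq i$, are $O(\e^2)$. Since $|\partial_z\vf_\e|\leq1/\e$, the right-hand side is $c_i^\e+O(\e)$.\qeda

\section{Accessory parameters and the action}

\subsection{Location of the parameters}

\noindent{\it Proof of Theorem A.} Let $w$ be the limit of $w^\e$ along any sequence $\e\to0$ for which this limit exists. It is symmetric and $0\leq w_{ij}\leq\alpha_i\alpha_j$. The first formula in \eqref{rep} follows from \eqref{ce} and Lemma \ref{conv}.

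To compute the row sums we introduce
$$\ell_{ij}^\e=\frac1{4\pi^2}\int_{\R^4}\mu_i\,q_j\psi_j\,dX .$$
By \eqref{id2}, $\sum_j\ell_{ij}^\e=2\alpha_i$, and by \eqref{psi}, $\ell_{ii}^\e\leq\alpha_i^2$. Hence $\sum_{j\neq i}\ell_{ij}^\e\geq h_i$. For $j\neq i$,
$$|w_{ij}^\e-\ell_{ij}^\e|\leq\frac1{4\pi^2}\int_{\R^4}\mu_i\left|\frac{|z_i-z_j|^2}{q_j}-1\right|dX .$$
For small $\delta$, the ball $B_\delta(P_i)$ contributes $O(\delta+\e^2)$. Outside this ball the integrand is at most
$$8\e^2|X-P_i|^{-6}\big(1+|z_i-z_j|^2|X-P_j|^{-2}\big),$$
whose integral is $O(\e^2)$ for fixed $\delta$. Thus $w_{ij}^\e-\ell_{ij}^\e\to0$, and
\begin{equation}\label{row}
\sum_{j\neq i}w_{ij}\geq h_i\qquad\text{for all }i.
\end{equation}
The coefficient of $z^{-2}$ in the expansion of $T$ at infinity is zero. Using the symmetry of $w$, this reads
\begin{equation}\label{dil}
\frac12\sum_ih_i=-\sum_ic_iz_i=\sum_{i<j}w_{ij}.
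\end{equation}
Therefore all the inequalities \eqref{row} are equalities. Finally, the two sides of the second formula in \eqref{rep} are rational functions which vanish at infinity and have the same principal parts.\qeda

\noindent{\it Proof of Theorem B.} By M\"obius invariance we may prove \eqref{sub} when all the points are finite. Choose a sequence $\e\to0$ along which the weights of every subfamily $F$ with $|F|\geq3$ converge, and call $w^F$ the limits. By the preceding proof each $w^F$ has row sums $1$. Given $E$, take $k\notin E$ and $F=E\cup\{k\}$. By Lemma \ref{comp},
$$\sum_{i,j\in E,\ i<j}w_{ij}\leq\sum_{i,j\in F,\ i<j}w^F_{ij}-\sum_{i\in E}w^F_{ik}=\frac{|E|+1}2-1,$$
which is \eqref{sub}.

If $|E|=n-1$, \eqref{sub} is an equality because of \eqref{w}. If $2\leq|E|\leq n-2$, keep the points $z_j$, $j\notin E$, fixed and different from $0$, and let the points $z_i$, $i\in E$, tend to $0$. The hyperbolic metric converges locally uniformly to that of the sphere punctured at $0$ and at the $z_j$, $j\notin E$ (see \cite{Hej}, \cite{Kra}). The function $T$ converges too, by elliptic estimates. Integrating $zT$ over a fixed small circle about $0$, we obtain
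$$\frac{|E|}2+\sum_{i\in E}c_iz_i\to\frac12 .$$
For any $w$ satisfying \eqref{w} and \eqref{rep} we have $\sum_{i\in E}c_iz_i=-\sum_{i,j\in E,\,i<j}w_{ij}+o(1)$. Hence the left-hand side of \eqref{sub} tends to $(|E|-1)/2$, however $w$ is chosen.

By a theorem of Edmonds \cite{Ed}, a nonnegative function on the edges of a complete graph with $N$ vertices is a convex combination of indicators of spanning trees if and only if its total sum is $N-1$ and its sum inside each nonempty set $E$ of vertices is at most $|E|-1$. This applies to the restriction of $2w$ to $\{1,\dots,n-1\}$, and gives \eqref{tree} when $z_n=\infty$.\qeda

\Remark For general orders the same proof gives $\sum_{i\in E,\,j\notin E}w_{ij}\geq h_k$ whenever $k\notin E$ and $\alpha_k+\sum_{i\in E}\alpha_i>2$.

\subsection{Contractions}

\noindent{\it Proof of Theorem C.} We write $I_\e(Z)$ for the value of $I_\e$ at $P_i=(z_i,0)$.\smallskip

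\noindent{\it Step 1.} Let $Z(t)$, $0\leq t\leq1$, be any smooth path from $Z$ to $Z'$ made of $n$-tuples of distinct points of $\C$. By \eqref{dI} and \eqref{ce},
$$I_\e(Z')-I_\e(Z)=-8\pi^2\int_0^1{\rm Re}\sum_ic_i^\e\,\dot z_i\,dt .$$
Since $|c_i^\e|\leq\sum_{j\neq i}|z_i-z_j|^{-1}$, we may let $\e\to0$ by Lemma \ref{conv} and dominated convergence. This shows that the integral of the right-hand side of \eqref{pol} depends only on the end points of the path, and that
\begin{equation}\label{lim}
S(Z')-S(Z)=\frac1{2\pi}\lim_{\e\to0}\big(I_\e(Z')-I_\e(Z)\big).
\end{equation}

\noindent{\it Step 2.} Assume $|z_i'-z_j'|\leq|z_i-z_j|$ for all $i,j$, and consider in $\R^4=\C\times\C$ the motion
$$P_i(t)=(z_i\cos t,\ z_i'\sin t),\qquad0\leq t\leq\pi/2 .$$
The functions $|P_i-P_j|^2=|z_i-z_j|^2\cos^2t+|z_i'-z_j'|^2\sin^2t$ are positive and nonincreasing. By \eqref{gam} and \eqref{dI}, for almost all $t$,
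$$0\leq-\frac d{dt}I_\e(P(t))\leq-4\pi^2\sum_{i<j}\alpha_i\alpha_j\frac d{dt}\ln|P_i-P_j|^2 .$$
We have $I_\e(P(0))=I_\e(Z)$ and, by invariance under $O(4)$, $I_\e(P(\pi/2))=I_\e(Z')$. Integrating in $t$ and using \eqref{lim}, we obtain \eqref{mono}.\smallskip

\noindent{\it Step 3.} By \eqref{pol} and \eqref{dil}, $S(\lambda Z)=S(Z)+2\pi(\sum h_i)\ln\lambda$ for $\lambda>0$. If $\lambda$ is the maximum which appears in \eqref{lip}, then \eqref{mono} applies to $\lambda Z$ and $Z'$, and \eqref{lip} follows.\qeda

\noindent We leave the following questions open.\medskip

\noindent1- In Theorem B, can $2w$ be taken to be a convex combination of Hamiltonian cycles?\medskip

\noindent2- Does the second formula in \eqref{rep} extend to every hyperbolic plane domain, with a positive measure on pairs of boundary points in place of $w$?\medskip

\noindent3- Is there a version of Theorem C for the spherical distance?

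\end{document}
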